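\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\tr{{\rm Tr}}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\sG{\mathsf G}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\parskip=6pt

\title[Renormalized GP hierarchy and Gibbs dynamics]
{Unconditional uniqueness for the renormalized Gross-Pitaevskii hierarchy and Gibbs dynamics on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness for the Wick-ordered cubic Gross-Pitaevskii hierarchy on any closed Riemannian surface, among solutions whose de Finetti measures have square integrable densities with respect to the $\Phi^4_2$ measure. It follows that on every closed surface the defocusing cubic NLS has a unique global flow preserving its Gibbs measure. On the square torus, we show that all time-dependent correlation functions of an interacting Bose gas at positive temperature converge to those of this flow.
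\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing cubic nonlinear Schr\"odinger (NLS) equation in two dimensions, at thermal equilibrium. We construct its flow on an arbitrary closed surface, and on the torus we derive this flow from the dynamics of a Bose gas. Both results come from one uniqueness theorem for the associated Gross-Pitaevskii (GP) hierarchy, in a class of solutions with infinite mass and energy.

Let $X$ be a smooth compact Riemannian surface without boundary. Fix $\kappa>0$, put $h=\kappa-\frac12\Delta$, and let $(e_a)$ be a real orthonormal basis with $he_a=\lambda_ae_a$. We write $c_a(u)=\la e_a,u\ra$, with scalar products antilinear in the first entry. Let $E_M$ be the complex span of the $e_a$ with $\lambda_a\le M^2$, equipped with the $L^2$ norm. Let $P_M$ be the projection onto $E_M$, and $u_M=P_Mu$. Throughout, $M\geq3$.

The free field $\mu_0$ is the law of $u=\sum_a z_a\lambda_a^{-1/2}e_a$, where the $z_a$ are independent standard complex Gaussians. Almost surely, $u$ lies in $H^{-s}(X)$ for all $s>0$, but not in $L^2(X)$. The interaction must therefore be renormalized. With $\sigma_M(x)=\E_{\mu_0}|u_M(x)|^2$, set
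\begin{equation}
\begin{split}
V_M&=\frac12\int_X\big(|u_M|^4-4\sigma_M|u_M|^2+2\sigma_M^2\big),\\
\cN^M&=P_M\big[(|u_M|^2-2\sigma_M)u_M\big].
\end{split}
\end{equation}
The Galerkin equation
\begin{equation}\label{galerkin}
i\partial_tu=hu+\cN^M(u),\qquad u\in E_M,
\end{equation}
is Hamiltonian and conserves the $L^2$ norm. Its flow $S^M_t$ is thus global, and preserves the marginal on $E_M$ of the probability measure $d\mu_M=Z_M^{-1}e^{-V_M}d\mu_0$.

As $M\to\infty$, the functions $V_M$ and $\cN^M_a=\la e_a,\cN^M\ra$ have limits $V$ and $\cN_a$ in $L^r(\mu_0)$ for all $r<\infty$. The Gibbs measure, or $\Phi^4_2$ measure, is $d\mu=Z^{-1}e^{-V}d\mu_0$. The Wick-ordered NLS is
\begin{equation}\label{nls}
i\partial_tu=hu+\cN(u),
\end{equation}
understood in time-integrated form for each coefficient $c_a$.

Bourgain \cite{B} proved that on the square torus, \eqref{nls} has a global flow preserving $\mu$. Fan, Ou, Staffilani and Wang \cite{FOSW} treated irrational tori, and Deng, Nahmod and Yue \cite{DNY} treated all odd powers on the square torus. These proofs use lattice point counting. For radial data on the disc, see Bourgain and Bulut \cite{BB}. On the round sphere, Burq, Camps, Sun and Tzvetkov \cite{BCST1} showed that the smoothing on which Bourgain's argument rests fails, and they have developed a quasilinear approach adapted to spherical harmonics \cite{BCST2}.

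On a general surface, Oh and Thomann \cite{OT}, following Burq, Thomann and Tzvetkov \cite{BTT}, obtained by compactness random solutions of \eqref{nls} with law $\mu$ at every time. That method does not show that the solutions are unique, or even that they are functions of their initial data. To our knowledge, this problem has remained open for a general metric.

A second problem is the microscopic origin of \eqref{nls}. Gibbs measures with nonlocal interaction in two and three dimensions were derived from Bose gases by Lewin, Nam and Rougerie \cite{LNR}, and by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS2}. The latter authors also derived the $\Phi^4_2$ measure on the torus \cite{FKSS3}. These results are static. As far as we know, time-dependent correlation functions have been derived only in one dimension \cite{FKSS1,RS}, where no renormalization is needed.

We approach both problems through the GP hierarchy. Let $\cP$ be the algebra of polynomials in finitely many of the $c_a,\overline{c_a}$. We encode a family of correlation functions as a linear functional $\gamma$ on $\cP$. Its $k$-particle density matrix is the formal eigenfunction series
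$$
\gamma^{(k)}(x_1,\dots,x_k;x_1',\dots,x_k')=\gamma\Big(\prod_{j=1}^ku(x_j)\overline{u(x_j')}\Big).
$$
For a smooth function $F$ of finitely many coefficients, define
\begin{equation}
\cL_MF=-i\sum_a\Big((\lambda_ac_a+\cN^M_a)\frac{\partial F}{\partial c_a}
-\overline{(\lambda_ac_a+\cN^M_a)}\,\frac{\partial F}{\partial\overline{c_a}}\Big),
\end{equation}
and define $\cL F$ in the same way with $\cN_a$ in place of $\cN_a^M$. Note that $\cL_M\cP\subset\cP$. The {\em renormalized GP hierarchy} is
\begin{equation}\label{GP}
\gamma_t(F)-\gamma_s(F)=\lim_{M\to\infty}\int_s^t\gamma_r(\cL_MF)\,dr,\qquad F\in\cP.
\end{equation}
In terms of the $\gamma^{(k)}$, this is the usual cubic hierarchy, with the divergent multiples of $\gamma^{(k)}$ subtracted from the contractions of $\gamma^{(k+1)}$. By a {\em solution} we mean a family $(\gamma_t)$ on a time interval such that each $\gamma_t(F)$ is continuous in $t$, \eqref{GP} holds, and
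\begin{equation}\label{apriori}
|\gamma_t(F)|\le C\|F\|_{L^2(\mu)},\qquad F\in\cP,
\end{equation}
with $C$ locally uniform in $t$.

At finite energy, uniqueness for the cubic hierarchy on $\R^3$ is due to Erd\H os, Schlein and Yau \cite{ESY}. Klainerman and Machedon \cite{KM} gave a proof conditional on a space-time bound. Chen, Hainzl, Pavlovi\'c and Seiringer \cite{CHPS} removed the need for that bound by means of the quantum de Finetti theorem. They write the solution at each time as a superposition of factorized states, and apply one-particle dispersive estimates to each of these states separately. This idea is our starting point. It has also led to unconditional uniqueness theorems for the NLS itself at positive regularity, see for instance \cite{CH}. For recent work on weak solutions of finite energy, see \cite{CHS}.

\section{Statement of main results}

\subsection{Prerequisites}
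Constants may depend on $X$ and $\kappa$. Fix $0\le\varphi\in C_c^\infty(\R)$ with $\varphi=1$ on $[0,1]$. By the semiclassical functional calculus (see \cite{BGT1}), the kernel $K_L$ of $\varphi(h/L^2)$ satisfies
\begin{equation}\label{kernel}
|K_L(x,y)|\le CL^2\big(1+L\,d(x,y)\big)^{-3},\qquad L\ge1.
\end{equation}
Consequently, with $C$ independent of $m\ge1$,
\begin{equation}\label{weyl}
\sum_{\lambda_a\le L^2}e_a(x)^2\le CL^2,\qquad \|f\|_\infty\le CL^{2/m}\|f\|_m\quad(f\in E_L).
\end{equation}
In particular, $\dim E_M\le CM^2$ and $\sigma_M\le C\log M$.

We use hypercontractivity: a polynomial $F$ of degree $k$ in Gaussian variables obeys $\|F\|_{L^r}\le(r-1)^{k/2}\|F\|_{L^2}$ for $r\ge2$. We also use Nelson's estimates, proved on surfaces in \cite{OT}. They state that for some $\theta>0$ and all $r<\infty$,
$$
\|V-V_M\|_{L^r(\mu_0)}\le C_rM^{-\theta},\qquad e^{-V_M}\to e^{-V}\ \text{ in }L^r(\mu_0).
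$$
Hence $\mu_M\to\mu$ in total variation, and for all functions $F$ and events $B$,
\begin{equation}\label{transfer}
\begin{split}
\|F\|_{L^r(\mu)}+\|F\|_{L^r(\mu_M)}&\le C\|F\|_{L^{2r}(\mu_0)},\\
\mu(B)&\le C\mu_M(B)+CM^{-12}.
\end{split}
\end{equation}
For the second line, split $B$ according to whether $|V-V_M|\le1$.

The next result is the codimension two case of the restriction theorem of Burq, G\'erard and Tzvetkov. We state it for spectral clusters, which is the form in which it is proved. It is also contained in Tacy's theorem for quasimodes.

\begin{theorem}[\cite{BGT2,Ta}]\label{thm-BGT}
Let $Y$ be a closed Riemannian manifold of dimension four, and $Y'\subset Y$ a closed submanifold of dimension two. If $\Phi$ lies in the spectral subspace of $\sqrt{-\Delta_Y}$ for $[R,R+1]$, $R\geq0$, then
$$
\|\Phi\|_{L^2(Y')}^2\le C(1+R)\log(2+R)\,\|\Phi\|^2_{L^2(Y)}.
$$
\end{theorem}

We now describe the Bose gas, for which $X=\R^2/\mathbb Z^2$. Let $v\in C_c^\infty(\R^2)$ be even and of positive type, with $\int v=1$, and let $v_\eps$ be the periodization of $\eps^{-2}v(\cdot/\eps)$. For $\nu>0$, let $\phi,\phi^*$ be the fields on the bosonic Fock space over $L^2(X)$, normalized by $[\phi(x),\phi^*(y)]=\nu\delta(x-y)$. Let $\sG(x-y)$ and $\sG_\nu(x-y)$ be the kernels of $h^{-1}$ and $\nu(e^{\nu h}-1)^{-1}$. With $n(x)=\phi^*(x)\phi(x)-\sG_\nu(0)$, the Hamiltonian is
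\begin{equation}
H=\int\phi^*h\phi+\frac12\iint n(x)v_\eps(x-y)n(y)\,dx\,dy-\Big(\int v_\eps\sG\Big)\int n.
\end{equation}
The Gibbs state and the dynamics are
$$
\rho_\nu=\frac{e^{-H}}{\tr\,e^{-H}},\qquad\omega_\nu(A)=\tr(A\rho_\nu),\qquad\alpha_t(A)=e^{itH/\nu}Ae^{-itH/\nu}.
$$
The Wick-ordered correlation functions $W_{\nu,k}$ are defined recursively by $W_{\nu,0}=1$ and
\begin{equation}\label{wick}
\omega_\nu\Big(\prod_{j=1}^k\phi^*(y_j)\prod_{i=1}^k\phi(x_i)\Big)
=\sum_\pi W_{\nu,k-|\pi|}\prod_{(i,j)\in\pi}\sG_\nu(x_i-y_j).
\end{equation}
Here $\pi$ runs over the partial matchings between the $x_i$ and the $y_j$, and $W_{\nu,k-|\pi|}$ is evaluated at the unmatched variables. Replacing $\omega_\nu,\phi,\phi^*,\sG_\nu$ by $\E_\mu,u,\bar u,\sG$ defines the classical functions $W_k$.

\begin{theorem}[\cite{FKSS3}]\label{thm-FKSS}
Let $\nu,\eps\to0$ in such a way that, for some $c>0$,
\begin{equation}\label{range}
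\eps\ge\exp\big(-(\log\nu^{-1})^{1/2-c}\big).
\end{equation}
Then every $W_k$ is continuous, and $W_{\nu,k}\to W_k$ uniformly on $X^{2k}$.
\end{theorem}

\subsection{Main results}
Our first theorem is unconditional, in the sense that it uses only the fixed-time bound \eqref{apriori}. No space-time norm or ansatz is imposed.

\begin{theorem}\label{thm-unique}
Let $X$ be any closed surface. Every solution of \eqref{GP} has the form $\gamma_t(F)=\int Fg_t\,d\mu$ with $g_t\in L^2(\mu)$, and $\|g_t\|_{L^1(\mu)}$ does not depend on $t$. In particular, two solutions that agree at one time agree at all times.
\end{theorem}

\begin{theorem}\label{thm-flow}
Let $X$ be any closed surface.
\begin{enumerate}
\item For all $T,s>0$, the Galerkin solutions $S_t^Mu_M$ converge in $\mu$-probability in $C([-T,T];H^{-s}(X))$. The limit $S_tu$ solves \eqref{nls} for $\mu$-a.e.\ $u$. Each $S_t$ preserves $\mu$, and $S_{t+t'}=S_t\circ S_{t'}$ holds $\mu$-a.e.
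\item The operator $\cL$ is essentially skew-adjoint on $\cP\subset L^2(\mu)$, and its closure generates the group $F\mapsto F\circ S_t$.
\item Let $u(t)$ be any stochastic process solving \eqref{nls} on an interval containing $0$. Suppose that the law of $u(t)$ has a density with respect to $\mu$ which is bounded in $L^2(\mu)$, locally uniformly in $t$. Then $u(t)=S_tu(0)$ almost surely.
\end{enumerate}
\end{theorem}

Part (3) applies in particular to the solutions of \cite{OT} on closed surfaces. On the torus, it identifies $S_t$ with Bourgain's flow.

For $F\in\cP$, let $\widehat F$ be the operator obtained by substituting $\phi_a=\int e_a\phi$ for $c_a$ and $\phi_a^*$ for $\overline{c_a}$, with all creation operators on the left.

\begin{theorem}\label{thm-bose}
Let $X=\R^2/\mathbb Z^2$, and let $\nu,\eps\to0$ subject to \eqref{range}.
\begin{enumerate}
\item For all $F_1,\dots,F_k\in\cP$ and $t_1,\dots,t_k\in\R$,
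$$
\omega_\nu\big(\alpha_{t_1}(\widehat F_1)\cdots\alpha_{t_k}(\widehat F_k)\big)\longrightarrow\int\prod_{j=1}^kF_j(S_{t_j}u)\,d\mu(u).
$$
\item Let $\Gamma_\nu\le C\rho_\nu$ be density matrices with de Finetti measure $g\,d\mu$, meaning that $\tr(\Gamma_\nu\widehat F)\to\int Fg\,d\mu$ for all $F\in\cP$, where $g\in L^2(\mu)$. Then for all $F\in\cP$ and $t\in\R$,
$$
\tr\big(\Gamma_\nu\alpha_t(\widehat F)\big)\longrightarrow\int F(S_tu)\,g(u)\,d\mu(u).
$$
\end{enumerate}
\end{theorem}

The results are restricted to the cubic equation. We prove convergence in probability, and do not obtain the fine description of the solution that \cite{B,DNY} give on the torus. The restrictions on $X$ and $\eps$ in Theorem \ref{thm-bose} are those of the static Theorem \ref{thm-FKSS}.

\subsubsection{The method}
In \cite{CHPS}, the a priori bound confines the de Finetti measure to a ball in $H^1$. Here it forces the measure to give little weight to sets that are unlikely under $\mu$. We test the measure against observables transported by $S^M_t$, which takes the place of the sum over Duhamel trees. The resulting error is, up to logarithms, $M^{-1}$ times the norm of the linearized flow.

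The energy method bounds the exponential growth rate of that norm by $\|u_M\|_\infty^2\sim\log^2M$, which is too large. We improve the rate to $\log M\log\log M$, for each fixed $u$ outside an unlikely set. This allows time steps of length $c/\log\log M$. At each step $M$ is replaced by $M^{12}$, and the lengths of the steps still have a divergent sum.

This last mechanism is that of Yudovich's uniqueness theorem \cite{Y}. The passage from hierarchies to Liouville equations is due to Ammari, Liard and Rouffort \cite{ALR}, and Liouville equations were used for existence at Gibbs regularity in \cite{AFS}. Finite-dimensional approximation of flows on Gaussian spaces goes back to Cruzeiro \cite{Cr}, see also \cite{AF}. The exponential integrability and Sobolev hypotheses of those two works are not available for $\cN$.

Sections \ref{sec-flow} and \ref{sec-bose} deduce Theorems \ref{thm-flow} and \ref{thm-bose} from Theorem \ref{thm-unique}. Sections \ref{sec-unique}--\ref{sec-end} prove Theorem \ref{thm-unique} and do not depend on them.

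\section{Proof of Theorem \ref{thm-flow}}\label{sec-flow}

Let $F\in\cP$. Invariance gives $\int\cL_MF\,d\mu_M=0$ for large $M$, and hence $\int\cL F\,d\mu=0$. Since $\cL$ is a derivation commuting with complex conjugation, it is skew-symmetric on $\cP$. This domain is dense, see Section \ref{sec-unique}.

If $g\in L^2(\mu)$ is orthogonal to $(\cL\mp1)\cP$, then $\gamma_t=e^{\pm t}\la g,\cdot\,\ra$ solves \eqref{GP}. By Theorem \ref{thm-unique}, $e^{\pm t}\|g\|_{L^1(\mu)}$ is constant, so $g=0$. Thus $\cL$ is essentially skew-adjoint. Let $U_t$ be the unitary group generated by its closure. For $f\in L^2(\mu)$, the unique solution with initial value $\la f,\cdot\,\ra$ is
\begin{equation}\label{thesolution}
\gamma_t(F)=\la f,U_tF\ra.
\end{equation}

\subsection{A convergence criterion}
The following lemma, of Trotter--Kato type, serves for both the Galerkin and the quantum approximation. Let $\cH_j$ be Hilbert spaces, and let $J_j:\cP\to\cH_j$ be linear maps with
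\begin{equation}\label{hyp1}
\la J_jF,J_jG\ra\to\la F,G\ra_{L^2(\mu)},\qquad F,G\in\cP.
\end{equation}
For $\xi_j\in\cH_j$ and $f\in L^2(\mu)$, we write $\xi_j\rightharpoonup f$ if $\|\xi_j\|$ is bounded and $\la\xi_j,J_jF\ra\to\la f,F\ra$ for all $F\in\cP$.

\begin{lemma}\label{lem-limit}
Let $L_j$ be self-adjoint on $\cH_j$. Suppose that for every $F\in\cP$ we have $J_jF\in D(L_j)$ and
\begin{equation}\label{hyp2}
iL_jJ_jF\rightharpoonup\cL F,\qquad\|L_jJ_jF\|\to\|\cL F\|_{L^2(\mu)}.
\end{equation}
Then $\xi_j\rightharpoonup f$ implies $e^{itL_j}\xi_j\rightharpoonup U_tf$ for all $t$.
\end{lemma}

\begin{proof}
For each $F$, the functions $t\mapsto\la\xi_j,e^{itL_j}J_jF\ra$ are uniformly bounded and uniformly Lipschitz. Since $\cP$ has countable dimension, any subsequence has a further subsequence along which they converge locally uniformly for all $F$. By \eqref{hyp1}, the limit $\gamma_t(F)$ satisfies \eqref{apriori}.

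By \eqref{hyp1} and \eqref{hyp2}, $\|iL_jJ_jF-J_jG\|\to\|\cL F-G\|_{L^2(\mu)}$ for $G\in\cP$. Therefore
$$
\Big|\gamma_t(F)-\gamma_s(F)-\int_s^t\gamma_r(G)\,dr\Big|\le C|t-s|\,\|\cL F-G\|_{L^2(\mu)}.
$$
Taking $G=\cL_MF$ gives \eqref{GP}. Every limit is thus given by \eqref{thesolution}, which means that $e^{-itL_j}\xi_j\rightharpoonup U_{-t}f$.
\end{proof}

\subsection{Construction of the flow}
Take $\cH_M=L^2(E_M,\mu_M)$ and $J_MF=F|_{E_M}$, with the unitary group $F\mapsto F\circ S_t^M$. Since $\cL_MF\to\cL F$ and $e^{-V_M}\to e^{-V}$ in every $L^r(\mu_0)$, \eqref{hyp1} and \eqref{hyp2} hold. Thus $F\circ S_t^M\rightharpoonup U_tF$ for $F\in\cP$. The norms converge too, so that
$$
\|F\circ S_t^M-G\|_{L^2(\mu_M)}\to\|U_tF-G\|_{L^2(\mu)},\qquad G\in\cP.
$$
As $\mu_M\to\mu$ in total variation, it follows that
\begin{equation}\label{inprob}
F(S_t^Mu_M)\to(U_tF)(u)\quad\text{in $\mu$-probability}.
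\end{equation}

Let $y_a^M(t)=e^{it\lambda_a}c_a(S_t^Mu_M)$. Then $|\partial_ty_a^M|=|\cN_a^M(S_t^Mu_M)|$. Invariance, \eqref{transfer} and \eqref{coeff} below give
$$
\E_{\mu_M}\|y_a^M\|^2_{H^1(-T,T)}\le C_T\lambda_a^{-1}\log^4(3+\lambda_a).
$$
By the embedding $H^1(-T,T)\subset C^{1/2}$, each coefficient is equicontinuous in probability. The right side is summable against $\lambda_a^{-s}$, so the high modes contribute uniformly little to the norm of $C([-T,T];H^{-s})$. With \eqref{inprob} for $F=c_a$, this proves convergence in probability in that space.

The limit $S_t$ preserves $\mu$, because $S_t^M$ preserves the marginal of $\mu_M$. By \eqref{inprob}, $U_tF=F\circ S_t$ on $\cP$. Both sides are isometries, so the identity holds on $L^2(\mu)$. The group law for $U_t$ gives that for $S_t$, and the identity $U_tc_a=c_a+\int_0^tU_s\cL c_a\,ds$ is \eqref{nls}. This proves (1) and (2).

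For (3), let $Y$ be a bounded random variable, and put $\gamma_t(F)=\E[YF(u(t))]$. The assumption on the laws gives \eqref{apriori}, and the chain rule gives \eqref{GP}. By \eqref{thesolution}, $\E[YF(u(t))]=\E[YF(S_tu(0))]$. Since $Y$ and $F$ are arbitrary, $u(t)=S_tu(0)$ almost surely. \qed

\section{Proof of Theorem \ref{thm-bose}}\label{sec-bose}

We take the $e_a$ to be sines and cosines. Let $\cH_\nu$ be the space of Hilbert--Schmidt operators on Fock space, and set
$$
\Omega=\rho_\nu^{1/2},\qquad J_\nu F=\widehat F\Omega,\qquad L_\nu=\nu^{-1}[H,\cdot\,].
$$
Then $e^{itL_\nu}(A\Omega)=\alpha_t(A)\Omega$. The number operator $N$ commutes with $H$. The observables below change $N$ by a bounded amount, and their norms on the sectors of $N$ grow at most polynomially. All their products are therefore defined sector by sector.

The Fourier coefficients of $\sG_\nu$ are positive, and
\begin{equation}\label{Gnu}
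0\le\lambda^{-1}-\nu(e^{\nu\lambda}-1)^{-1}\le\nu/2.
\end{equation}
By dominated convergence and the Hausdorff--Young inequality, $\sG_\nu\to\sG$ in $L^r(X)$ for all $r<\infty$. Moreover, $|\sG_\nu|\le \sG_\nu(0)\le C\log\nu^{-1}$. With \eqref{wick} and Theorem \ref{thm-FKSS}, this gives
\begin{equation}\label{number}
\omega_\nu\big((1+\nu N)^k\big)\le C_k(\log\nu^{-1})^k.
\end{equation}

\subsection{Convergence to the hierarchy}

\begin{lemma}\label{lem-bbgky}
The maps $J_\nu$ and operators $L_\nu$ satisfy \eqref{hyp1} and \eqref{hyp2}.
\end{lemma}

\begin{proof}
The commutation relations give
\begin{equation}\label{comm}
\nu^{-1}[\phi_a,H]=(\lambda_a+r_{\nu,a})\phi_a+Q_a,
\end{equation}
where
$$
Q_a=\iint e_a(x)v_\eps(x-y)\big(\phi^*(y)\phi(y)\phi(x)-\sG_\nu(0)\phi(x)-\sG_\nu(x-y)\phi(y)\big)dx\,dy.
$$
If $e_a$ has frequency $\ell\in\mathbb Z^2$, then
$$
r_{\nu,a}=\int v_\eps\sG_\nu\,(\cos(2\pi\ell\cdot x)-1)\,dx+\int v_\eps(\sG_\nu-\sG)+\frac\nu2v_\eps(0).
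$$
The first term is at most $C_a\eps\|v_\eps\|_{4/3}\|\sG_\nu\|_4\le C_a\eps^{1/2}$ in modulus. The other two are $O(\nu\eps^{-2})$, by \eqref{Gnu} and $\widehat v\ge0$. Thus $r_{\nu,a}\to0$.

By \eqref{comm} and the Leibniz rule, $J_\nu F\in D(L_\nu)$, and the lemma reduces to the following claim. Take any ordered product of operators $\phi_a,\phi_a^*$ and at most two operators $Q_a,Q_a^*$. Then its expectation in $\omega_\nu$ converges to the $\mu$-expectation of the corresponding product of $c_a,\overline{c_a},\cN_a,\overline{\cN_a}$.

Normal ordering and \eqref{wick} express the expectation as a sum over partial matchings of the fields. A matched pair contributes $\sG_\nu$, or $\sG_\nu+\nu\delta$ if the annihilation operator stands on the left. The unmatched fields contribute a function $W_{\nu,k}$, or zero if their numbers of creation and annihilation operators differ. The subtractions in $Q_a$ cancel exactly the matchings with a pair inside $Q_a$. Only pairs joining different factors remain.

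Consider first a term containing some $\nu\delta$. Two cubic factors are joined by at most two delta functions, and these involve disjoint variables. All delta functions can therefore be integrated out. Bounding the other factors in $L^\infty$ shows that the term is $O(\nu\eps^{-4}(\log\nu^{-1})^C)$, which tends to zero by \eqref{range}.

In each remaining term, fix the difference $x-y=O(\eps)$ in each cubic factor, and integrate over all other variables. Use H\"older's inequality, $\sG_\nu\to\sG$ in $L^r$, the continuity of translations in $L^r$, and Theorem \ref{thm-FKSS}. They show that the integral converges, uniformly in these differences, to the one with $\sG$, $W_k$ and $x=y$. Since $\int v_\eps=1$ and $\|v_\eps\|_1\le C$, the term has the same limit.

The sum of these limits is the classical expectation. Indeed, expand the latter by the classical version of \eqref{wick}, with $u$ convolved with a smooth approximate identity. The Wick cube of the mollified field, tested against $e_a$, converges to $\cN_a$ in $L^2(\mu_0)$ by dominated convergence of its Fourier expansion. It then converges in every $L^r(\mu)$, by hypercontractivity and \eqref{transfer}. Meanwhile the mollified $\sG$ converges in $L^r$, and the mollified $W_k$ converge uniformly.
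\end{proof}

\subsection{Products at different times}
The bound \eqref{number} diverges as $\nu\to0$, so we need a separate estimate for products.

\begin{lemma}\label{lem-products}
Let each of $\psi_1,\dots,\psi_k$ be some $\phi_a$ or $\phi_a^*$. Then the norm in $\cH_\nu$ of $\alpha_{t_1}(\psi_1)\cdots\alpha_{t_k}(\psi_k)\Omega$ stays bounded as $\nu\to0$.
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ near $0$. Put $A_j=\alpha_{t_j}(\psi_j)$, and for $0\le\theta\le1$ define
$$
B_j^\theta=\int m_\theta(s)\,e^{isH}A_je^{-isH}\,ds,\qquad\text{where}\quad\int m_\theta(s)e^{isx}\,ds=e^{\theta x}\chi(x).
$$
We have $\|m_\theta\|_1\le C$. In an eigenbasis of $H$ one sees that $B_j^0e^{-\theta H}=e^{-\theta H}B_j^\theta$. Hence
$$
B_1^0\cdots B_k^0\,\Omega=\prod_{j=1}^k\big(B_j^{(j-1)/(2k)}\,\Omega^{1/k}\big).
$$
In the Schatten norm of order $2k$, each factor is at most
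$$
C\|\psi_j\Omega^{1/k}\|_{2k}\le C\,\omega_\nu\big((\psi_j^*\psi_j)^k\big)^{1/(2k)}\le C.
$$
Here we used Lemma \ref{lem-bbgky} and the Lieb--Thirring inequality $\tr(BAB)^k\le\tr(B^kA^kB^k)$ for $A,B\ge0$ \cite{LT}. By H\"older's inequality, $\|B_1^0\cdots B_k^0\Omega\|\le C$.

The difference $A_1\cdots A_k\Omega-B_1^0\cdots B_k^0\Omega$ equals
$$
\sum_{j=1}^kA_1\cdots A_{j-1}\,D_j\,B_{j+1}^{1/2}\cdots B_k^{1/2},\qquad D_j=(A_j-B_j^0)\Omega.
$$
Since $D_j=(1-\chi(\nu L_\nu))A_j\Omega$, Lemma \ref{lem-bbgky} gives $\|D_j\|\le C\nu\|L_\nu\psi_j\Omega\|\le C\nu$. On the sector $N=n$, the operators $A_i$ and $B_i^\theta$ have norm at most $C(1+\nu n)^{1/2}$. By \eqref{number}, the $j$-th term therefore has norm at most
$$
C\|(1+\nu N)^kD_j\|\le C\|D_j\|^{1/2}\|(1+\nu N)^{2k}D_j\|^{1/2}\le C\nu^{1/2}(\log\nu^{-1})^C.\qedhere
$$
\end{proof}

We prove by induction on $k$ that
\begin{equation}\label{induct}
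\alpha_{t_1}(\widehat F_1)\cdots\alpha_{t_k}(\widehat F_k)\Omega\rightharpoonup\prod_{j=1}^kF_j\circ S_{t_j}.
\end{equation}
For $k=0$ this follows from \eqref{hyp1}. By the induction hypothesis,
$$
\xi_\nu:=\alpha_{t_2-t_1}(\widehat F_2)\cdots\alpha_{t_k-t_1}(\widehat F_k)\Omega\rightharpoonup f:=\prod_{j\ge2}F_j\circ S_{t_j-t_1}.
$$
By Lemma \ref{lem-products}, $\widehat F_1\xi_\nu$ is bounded. For $G\in\cP$, normal ordering gives $\widehat F_1^*J_\nu G=J_\nu(\overline{F_1}G)+O(\nu)$ in $\cH_\nu$. Hence $\widehat F_1\xi_\nu\rightharpoonup F_1f$. Applying Lemma \ref{lem-limit} with $t=t_1$ gives \eqref{induct}. Pairing with $\Omega=J_\nu1$ proves (1).

For (2), the bound $\Gamma_\nu\le C\Omega^2$ gives $\Gamma_\nu^{1/2}=T_\nu\Omega$ with $\|T_\nu\|^2\le C$. Then $\xi_\nu=\Gamma_\nu^{1/2}T_\nu$ is bounded in $\cH_\nu$, and $\tr(\Gamma_\nu A)=\la\xi_\nu,A\Omega\ra$. Thus $\xi_\nu\rightharpoonup\bar g$, and Lemma \ref{lem-limit} applies. \qed

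\section{Proof of Theorem \ref{thm-unique}}\label{sec-unique}

From now on, $X$ is again an arbitrary closed surface.

\subsection{Setup of the proof}
Polynomials are dense in the spaces $L^r$ and $W^{1,r}$, $1<r<\infty$, of a finite-dimensional Gaussian measure \cite{Bog}. Bounded functions of finitely many coefficients are dense in $L^2(\mu)$, so \eqref{transfer} shows that $\cP$ is dense in $L^2(\mu)$. By \eqref{apriori}, every solution has a de Finetti representation
\begin{equation}
\gamma_t(F)=\int Fg_t\,d\mu,\qquad\gamma_t^{(k)}=\int\big(|u\ra\la u|\big)^{\otimes k}g_t(u)\,d\mu(u),
\end{equation}
with $g_t$ locally bounded and weakly continuous in $L^2(\mu)$. Here the Riesz theorem does the work of the abstract de Finetti theorem. It also allows complex measures, which were needed for the products in Section \ref{sec-bose}.

For a function $F$ of $u_M$, we have $\|\cL F\|_{L^2(\mu)}\le C_M\|\nabla F\|_{L^8(\mu_0)}$. By density, \eqref{GP} therefore extends to
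\begin{equation}\label{liouville}
\frac d{dt}\int Fg_t\,d\mu=\int(\cL F)\,g_t\,d\mu
\end{equation}
for all smooth $F$ on $E_M$ with $F$ and $\nabla F$ bounded. Below, $|\nabla F|$ denotes the norm of the real-linear differential. Our main lemma moves such a test function through one time step.

\begin{lemma}\label{lem-main}
There is $c_0>0$ such that the following holds for large $M$, with $\delta_M=c_0/\log\log M$. Let $|\delta|\le\delta_M$, and let $F\in C^\infty(E_M)$ satisfy $|F|\le1$ and $|\nabla F|\le M^{1/4}$. Then there is $F'\in C^\infty(E_M)$ with $|F'|\le1$ and $|\nabla F'|\le M^3$ such that every solution satisfies
$$
\Big|\int Fg_{t+\delta}\,d\mu-\int F'g_t\,d\mu\Big|\le M^{-1/4}\sup_s\|g_s\|_{L^2(\mu)},
$$
where $s$ ranges between $t$ and $t+\delta$.
\end{lemma}

This lemma implies Theorem \ref{thm-unique}. Fix times $s,t$ and a smooth function $F$ of finitely many coefficients, with $|F|\le1$ and bounded gradient. Take $M_0$ large, and put $M_j=M_0^{12^j}$. Since $M_j^3=M_{j+1}^{1/4}$, the function produced by the lemma at level $M_j$ satisfies its hypotheses at level $M_{j+1}$. Moreover,
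\begin{equation}
\sum_{j\ge0}\delta_{M_j}=\sum_{j\ge0}\frac{c_0}{j\log12+\log\log M_0}=\infty.
\end{equation}
Finitely many steps thus lead from $t$ to $s$, and
$$
\Big|\int Fg_t\,d\mu\Big|\le\|g_s\|_{L^1(\mu)}+C\sum_{j\ge0}M_j^{-1/4}.
$$
Let $M_0\to\infty$ and take the supremum over $F$. This gives $\|g_t\|_{L^1(\mu)}\le\|g_s\|_{L^1(\mu)}$, and equality follows by exchanging $s$ and $t$. Applied to the difference of two solutions, it gives uniqueness.

\subsection{Gaussian bounds}
The truncation error $P_M(\cN-\cN^M)$ is not small in $L^2(X)$. By \eqref{remainder} below, it is small in any direction that depends only on the low modes.

\begin{lemma}\label{lem-gauss}
For $m\ge\log M$ and $t\in\R$,
\begin{equation}\label{sup}
\begin{split}
\|u_M\|_{L^m(\mu_0;L^\infty)}&\le C(m\log M)^{1/2},\\
\|e^{-ith}\cN^M\|_{L^m(\mu_0;L^\infty)}&\le C(m\log M)^{3/2}.
\end{split}
\end{equation}
Let $r<\infty$, and write $\cN^\infty=\cN$. If $\psi:E_M\to E_M$ is measurable with $\|\psi\|_2\le1$ everywhere, then for $M\le M'\le\infty$,
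\begin{equation}\label{remainder}
\big\|\la\psi(u_M),\cN^{M'}-\cN^M\ra\big\|_{L^r(\mu_0)}\le C_rM^{-1}\log^2M.
\end{equation}
Finally, uniformly in $M$,
\begin{equation}\label{coeff}
\|\cN_a^M\|_{L^r(\mu_0)}\le C_r\lambda_a^{-1/2}\log^2(3+\lambda_a).
\end{equation}
\end{lemma}

\begin{proof}
Let $f\in E_M$, and let $w_1,w_2,w_3$ be independent copies of $u_M$. By Wick's theorem, $\E|\la f,\cN^M\ra|^2=2\,\E|\la f,w_1w_2w_3\ra|^2$. With $f=h\tilde f$,
$$
\la f,w_1w_2w_3\ra=\kappa\la\tilde f,w_1w_2w_3\ra+\tfrac12\la\nabla\tilde f,\nabla(w_1w_2w_3)\ra.
$$
The covariances of $w_i$ and $\nabla w_i$ are operators on $L^2$ of norm at most $\kappa^{-1}$ and $2$. In each term, average first over the differentiated factor, or over $w_1$ if there is none. This gives
\begin{equation}\label{variance}
\E|\la f,\cN^M\ra|^2\le C\|\sigma_M\|_\infty^2\|\tilde f\|_{H^1}^2\le C\log^2M\,\la f,h^{-1}f\ra.
\end{equation}
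For $f=e^{ith}P_M\delta_x$ we have $\la f,h^{-1}f\ra=\sigma_M(x)$. Hence $(e^{-ith}\cN^M)(x)$ has variance at most $C\log^3M$. Hypercontractivity, integration in $x$ and \eqref{weyl} give the second bound in \eqref{sup}, because $M^{2/m}\le e^2$. The first follows in the same way.

For \eqref{remainder}, let $M'<\infty$, $y=u_{M'}-u_M$ and $\tilde\sigma=\sigma_{M'}-\sigma_M$. Then $P_M(\cN^{M'}-\cN^M)$ is the projection onto $E_M$ of
\begin{equation}\label{binomial}
2(|u_M|^2-\sigma_M)y+u_M^2\bar y+2u_M(|y|^2-\tilde\sigma)+\overline{u_M}\,y^2+(|y|^2-2\tilde\sigma)y.
\end{equation}
The field $y$ is independent of $u_M$. Let $\mathsf C$ be its covariance kernel. The Wick powers of $y$ in \eqref{binomial} have covariance kernels $\mathsf C^j$ or $2\mathsf C^j$, with pointwise powers $j\le3$. We claim that these have operator norm at most $CM^{-2}$.

Split $\mathsf C=\sum_{n\ge0}\mathsf C_n$ according to $4^nM^2<\lambda_a\le4^{n+1}M^2$. Then $\|\mathsf C_n\|\le4^{-n}M^{-2}$, and $\mathsf C_n(x,x)\le C$ by \eqref{weyl}. Multiplying the kernel of an operator $A$ by $\mathsf C_n$ produces $\sum\lambda_a^{-1}e_aAe_a$, summed over the $n$-th block. Its norm is at most $\|A\|\sup_x\mathsf C_n(x,x)$. Taking for $A$ the factor of highest frequency, we get
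$$
\|\mathsf C^j\|\le C\sum_{n\geq0}(1+n)^24^{-n}M^{-2}\le CM^{-2}.
$$
Conditionally on $u_M$, the $L^2$ norm of the scalar product in \eqref{remainder} is thus at most $CM^{-1}(\log M+\|u_M\|_\infty^2)$. Hypercontractivity in $y$ and \eqref{sup} give \eqref{remainder}. The case $M'=\infty$ follows by passing to the limit.

Finally, put $L=3+\lambda_a^{1/2}$. For $M\le L$, \eqref{coeff} follows from \eqref{variance}. For $M>L$, add the bound \eqref{remainder} for $\cN_a^M-\cN_a^L$.
\end{proof}

\section{A collapsing estimate}

The only dispersive input is an estimate of Klainerman--Machedon type \cite{KM}. For product data, a stronger bound follows from Hani's bilinear estimate \cite{Ha}. We need general two-particle data, but any exponent below $2$ would suffice.

\begin{lemma}\label{lem-collapse}
Let $L\ge1$, and let $\Psi_0$ be a finite linear combination of functions $e_b(x)e_a(y)$ with $\lambda_a\le L^2$. Then $\Psi(t)=e^{-it(h_x+h_y)}\Psi_0$ satisfies
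$$
\int_0^1\!\int_X|\Psi(t,x,x)|^2\,dx\,dt\le CL^{7/4}\|\Psi_0\|^2_{L^2(X\times X)}.
$$
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality and \eqref{weyl} give the bound with $L^2$ in place of $L^{7/4}$. We may therefore assume that $L$ is large.

Decompose $\Psi=\sum_n\Psi_n$ according to the spectral intervals $[n,n+1)$ of $h_x+h_y$. Choose a Schwartz function $\eta$ with compactly supported Fourier transform and $|\eta|\ge1$ on $[0,1]$. The time frequencies of the functions $\eta(t)\Psi_n(t,x,x)$ have bounded overlap. By Plancherel's theorem, it suffices to prove
\begin{equation}\label{trace}
\int_X|\Phi(x,x)|^2\,dx\le CL^{7/4}\|\Phi\|_{L^2(X\times X)}^2
\end{equation}
for $\Phi=\Psi_n(t)$, uniformly in $n$ and $t$. Put $R=\sqrt{n+1}$.

\noindent$\bullet$ {\em The case $R\le2L^{3/2}$.}
The function $\Phi$ lies in a spectral subspace of $\sqrt{-\Delta_{X\times X}}$ for an interval of bounded length contained in $[0,2R]$. Theorem \ref{thm-BGT}, applied to the diagonal, gives \eqref{trace}.

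\noindent$\bullet$ {\em The case $R>2L^{3/2}$.}
Fix $y$, and let $f=\Phi(\cdot,y)$. Only eigenvalues with $|\lambda_b-R^2|\le2L^2$ occur in $f$. With $\Lambda=2(R^2-\kappa)\ge R^2$, we thus have
\begin{equation}\label{quasimode}
-\Delta f=\Lambda f+q,\qquad\|q\|_2\le4L^2\|f\|_2,\qquad\|\nabla f\|_2\le CR\|f\|_2.
\end{equation}
We claim that for all $z\in X$ and $r=1/L$,
\begin{equation}\label{ball}
\int_{B(z,r)}|f|^2\le C\Big(\frac1L+\frac LR\Big)\|f\|_2^2\le CL^{-1/2}\|f\|_2^2.
\end{equation}
This is a standard non-concentration bound (compare \cite{So}), and we include the proof.

Let $\|f\|_2=1$. Let $\zeta$ be $(r^2+d(z,\cdot)^2)^{1/2}$ times a smooth cutoff, independent of $r$, which equals $1$ near $z$ and is supported within the injectivity radius. In normal coordinates one finds
$$
|\nabla\zeta|\le C,\quad|\Delta\zeta|\le CL,\quad|\Delta^2\zeta|\le CL^3,\quad{\rm Hess}\,\zeta\ge cL\,\mathbf 1_{B(z,2r)}-C.
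$$
Pairing \eqref{quasimode} with $2\nabla\zeta\cdot\nabla f+(\Delta\zeta)f$ gives the Rellich identity
$$
2\int{\rm Hess}\,\zeta(\nabla f,\nabla\bar f)=\frac12\int(\Delta^2\zeta)|f|^2+{\rm Re}\,\la q,2\nabla\zeta\cdot\nabla f+(\Delta\zeta)f\ra.
$$
The right side is at most $CL^2R$. Hence $\int_{B(z,2r)}|\nabla f|^2\le C(R^2/L+LR)$.

Next, take $0\le\vartheta\le1$ supported in $B(z,2r)$, with $\vartheta=1$ on $B(z,r)$ and $|\Delta\vartheta|\le CL^2$. Pairing \eqref{quasimode} with $\vartheta f$ gives
$$
\Lambda\int\vartheta|f|^2\le\int\vartheta|\nabla f|^2+CL^2,
$$
and \eqref{ball} follows.

Since $\Phi(x,\cdot)\in E_L$, we have $\Phi(x,x)=\int K_L(x,y)\Phi(x,y)\,dy$. By \eqref{kernel},
$$
\int_X|\Phi(x,x)|^2\,dx\le CL^2\iint\big(1+L\,d(x,y)\big)^{-3}|\Phi(x,y)|^2\,dx\,dy.
$$
For fixed $y$, cover $X$ by balls of radius $1/L$ with bounded overlap, and apply \eqref{ball} to each. The weights have a bounded sum, so the right side is at most $CL^{3/2}\|\Phi\|^2$.
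\end{proof}

\section{$L^2$-bounds for the linearized flow}

In this section $M$ is large, and
$$
\Theta=\log^4M,\qquad\tau=\Theta^{-3}.
$$
Over a time $\tau$, the growth of the linearized flow will be controlled by
\begin{equation}
\cA(u)=\sup_{f\in E_M,\ \|f\|_2=1}\ \frac1\tau\int_0^\tau\big\|(e^{-ith}u)(e^{-ith}f)\big\|_2^2\,dt,\qquad u\in E_M.
\end{equation}

\subsection{A random operator bound}
The quantity $\cA(u_M)$ is the squared norm of a Gaussian matrix. The noncommutative Khintchine inequality \cite{LPP} only bounds it by $\log^2M$. We follow the proof of that inequality by Gaussian integration by parts (see \cite{Tr}), but keep its two variance parameters separate.

\begin{lemma}\label{lem-matrix}
Let $T_a:\cH\to\mathcal K$ be finitely many operators between Hilbert spaces, with $\dim\cH=n<\infty$. Suppose that the indices are partitioned into blocks $\mathcal B_i$, with
$$
\Big\|\sum_{a\in\mathcal B_i}T_a^*T_a\Big\|\le\alpha_i,\qquad\Big\|\sum_{a\in\mathcal B_i}T_aT_a^*\Big\|\le\beta_i.
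$$
Then for every integer $p\ge2$, the operator $T=\sum_az_aT_a$ satisfies
$$
\E\|T\|^{2p}\le nD^p,\qquad D=\sum_i\sum_{k=0}^{p-1}\alpha_i^{1-\frac k{p-1}}\beta_i^{\frac k{p-1}}.
$$
\end{lemma}

\begin{proof}
We may assume that $\mathcal K$ is finite-dimensional. The rule $\E[\overline{z_a}F]=\E[\partial F/\partial z_a]$ gives
$$
\E\,\tr(T^*T)^p=\sum_{k=0}^{p-1}\sum_a\E\,\tr\big[T_a^*(TT^*)^kT_a(T^*T)^{p-1-k}\big].
$$
Choose orthonormal eigenbases with $T^*Tx_j=s_jx_j$ and $TT^*y_l=s_l'y_l$. For a fixed block, put $m_{jl}=\sum_{a\in\mathcal B_i}|\la y_l,T_ax_j\ra|^2$. Then $\sum_lm_{jl}\le\alpha_i$ and $\sum_jm_{jl}\le\beta_i$. With $\theta=k/(p-1)$, H\"older's inequality bounds the contribution of this block by
\begin{align*}
\sum_{j,l}m_{jl}\,s_j^{p-1-k}(s_l')^k
&\le\Big(\sum_{j,l}m_{jl}s_j^{p-1}\Big)^{1-\theta}\Big(\sum_{j,l}m_{jl}(s_l')^{p-1}\Big)^\theta\\
&\le\alpha_i^{1-\theta}\beta_i^\theta\,\tr(T^*T)^{p-1}.
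\end{align*}
Therefore
$$
\E\,\tr(T^*T)^p\le D\,\E\,\tr(T^*T)^{p-1}\le Dn^{1/p}\big(\E\,\tr(T^*T)^p\big)^{1-1/p},
$$
which implies the claim.
\end{proof}

\begin{lemma}\label{lem-A}
There is a constant $A$ such that, for large $M$,
$$
\mu_0\big(\cA(u_M)>A\log M\log\log M\big)\le M^{-26}.
$$
\end{lemma}

\begin{proof}
Take $\cH=E_M$ and $\mathcal K=L^2([0,\tau]\times X,\tau^{-1}dt\,dx)$. For $\lambda_a\le M^2$, let
$$
(T_af)(t,x)=\lambda_a^{-1/2}e^{-it\lambda_a}e_a(x)\,(e^{-ith}f)(x).
$$
Then $\cA(u_M)=\|T\|^2$. We use the blocks $\mathcal B_0=\{\lambda_a\le1\}$ and $\mathcal B_i=\{4^{i-1}<\lambda_a\le4^i\}$, where $i\le C\log M$. By \eqref{weyl},
\begin{equation}\label{block}
\sum_{a\in\mathcal B_i}\lambda_a^{-1}e_a(x)^2\le C,
\end{equation}
so we can take $\alpha_i=C$.

The norm of $\sum_{a\in\mathcal B_i}T_aT_a^*$ is the squared norm of the map $(f_a)\mapsto\sum_{a\in\mathcal B_i}T_af_a$ on $\bigoplus_a\cH$. By \eqref{block} and the Cauchy--Schwarz inequality, it is at most $C$. On the other hand, $\sum_aT_af_a=\Psi(t,x,x)$, where
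$$
\Psi_0(x,y)=\sum_{a\in\mathcal B_i}\lambda_a^{-1/2}f_a(x)e_a(y),\qquad\|\Psi_0\|^2\le C4^{-i}\sum_a\|f_a\|_2^2.
$$
By Lemma \ref{lem-collapse} with $L=2^i$, we can take $\beta_i=C\min(1,\tau^{-1}2^{-i/4})$.

Let $p=\lceil\log M\rceil$ and $i_0=\lceil8\log_2\tau^{-1}\rceil\le C\log\log M$. Each block with $i\le i_0$ contributes at most $Cp$ to $D$. For $i>i_0$ we have $\beta_i\le C2^{-i/8}$, and the block contributes at most
$$
C\sum_{k\ge0}2^{-\frac{ik}{8(p-1)}}\le C\Big(1+\frac pi\Big).
$$
Summing over $i\le C\log M$ gives $D\le C\log M\log\log M$. By Lemma \ref{lem-matrix} and Markov's inequality, the probability in question is at most $CM^2(C/A)^p$. It remains to take $A$ large.
\end{proof}

\subsection{Bounds along a fixed trajectory}

\begin{proposition}\label{prop-stable}
There is $c_0>0$ such that the following holds for large $M$, with $\delta_M=c_0/\log\log M$. There is a compact set $\Sigma\subset E_M$ with $\mu_M(u_M\notin\Sigma)\le M^{-12}$ such that
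\begin{equation}\label{stable}
\big\|(DS^M_{t-s})(S^M_s\tilde u)\big\|\le M^{1/8}
\end{equation}
whenever $|s|,|t|\le\delta_M$ and ${\rm dist}(\tilde u,\Sigma)\le M^{-2}$.
\end{proposition}

\begin{proof}
Put $K=A\log M\log\log M$. Let $\Sigma$ be the set of $u\in E_M$ for which $u(t)=S_t^Mu$ satisfies
\begin{equation}\label{good}
\|u(t)\|_\infty\le\Theta,\qquad\|e^{-i(t-s)h}\cN^M(u(s))\|_\infty\le\Theta,\qquad\cA(u(j\tau))\le K,
\end{equation}
for all $s,t\in[-1,1]$ and all integers $j$ with $|j|\tau\le1$. This set is compact.

\noindent$\bullet$ {\em The measure of $\Sigma$.}
By invariance, \eqref{transfer} and Lemma \ref{lem-A}, the third condition fails with $\mu_M$-probability at most $C\tau^{-1}M^{-13}$.

For fixed $s,t$, use invariance, \eqref{transfer}, and \eqref{sup} with $m=\lceil\log M\rceil$. They show that the first two norms exceed $\Theta/2$ with probability at most $C(C/\log M)^{m/2}$, which decays faster than any power of $M$. If $\|u(0)\|_\infty\le\Theta$, then conservation of mass, \eqref{weyl} and \eqref{galerkin} show that both norms are Lipschitz in $(s,t)$, with constant bounded by a fixed power of $M$. A union bound over a grid of polynomial size now gives $\mu_M(u_M\notin\Sigma)\le M^{-12}$.

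\noindent$\bullet$ {\em Growth near a trajectory starting in $\Sigma$.}
Fix $u\in\Sigma$. Let $\tilde u(t)$ solve \eqref{galerkin}, with $\|\tilde u(t)-u(t)\|_\infty\le1$ on an interval $J\subset[-\delta_M,\delta_M]$. Let $w\ne0$ solve the linearized equation
\begin{equation}\label{lin}
i\partial_tw=hw+P_M\big[2(|\tilde u|^2-\sigma_M)w+\tilde u^2\bar w\big].
\end{equation}
Only the last term changes the $L^2$ norm, so
\begin{equation}\label{growth}
\Big|\frac d{dt}\log\|w\|_2\Big|\le\frac{\|\tilde uw\|_2^2}{\|w\|_2^2}.
\end{equation}

Consider $I=J\cap[j\tau,(j+1)\tau]$, and choose $t_0\in I$. Define the free waves
$$
w_0(t)=e^{-i(t-t_0)h}w(t_0),\qquad u_0(t)=e^{-i(t-j\tau)h}u(j\tau).
$$
The bracket in \eqref{lin} has $L^2$ norm at most $C\Theta^2\|w\|_2$, and $\tau\Theta^2=\Theta^{-1}$. By Duhamel's formula and \eqref{good}, we have on $I$
$$
\|w-w_0\|_2\le C\Theta^{-1}\|w(t_0)\|_2,\qquad\|\tilde u-u_0\|_\infty\le1+\tau\Theta\le2.
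$$
Hence $\|w\|_2\ge\frac12\|w(t_0)\|_2$ and $\|\tilde uw\|_2\le\|u_0w_0\|_2+C\|w(t_0)\|_2$ on $I$. By the definition of $\cA$, the integral of \eqref{growth} over $I$ is at most $C\tau K$.

At most $4\delta_M/\tau$ such intervals cover $J$. For $s,t\in J$, we obtain
\begin{equation}\label{growth2}
\log\frac{\|w(t)\|_2}{\|w(s)\|_2}\le C\delta_MK=CAc_0\log M\le\frac18\log M,
\end{equation}
where the last inequality fixes $c_0$.

\noindent$\bullet$ {\em Nearby initial data.}
Let $B\subset E_M$ be the closed ball of radius $M^{-2}$ about $u$. Let $\delta'\le\delta_M$ be maximal such that $\|S_t^M\tilde u-S_t^Mu\|_\infty\le1$ for all $\tilde u\in B$ and $|t|\le\delta'$. For these times, \eqref{growth2} gives $\|DS_t^M\|\le M^{1/8}$ on $B$. By \eqref{weyl} and the convexity of $B$,
$$
\|S_t^M\tilde u-S_t^Mu\|_\infty\le CM\cdot M^{1/8}M^{-2}\le\tfrac12.
$$
By continuity, $\delta'=\delta_M$. Thus \eqref{growth2} holds with $J=[-\delta_M,\delta_M]$ for every $\tilde u\in B$, which is \eqref{stable}.
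\end{proof}

\section{Concluding the proof}\label{sec-end}

It remains to prove Lemma \ref{lem-main}. Take $c_0$ and $\Sigma$ from Proposition \ref{prop-stable}. Mollifying a function of the distance to $\Sigma$ gives $\chi\in C_c^\infty(E_M)$ with $0\le\chi\le1$ and $|\nabla\chi|\le3M^2$, which equals $1$ near $\Sigma$ and is supported within distance $M^{-2}$ of $\Sigma$. Define
$$
G_s=(\chi F)\circ S_s^M,\qquad F'=G_\delta.
$$
Clearly $|G_s|\le1$. Let $|s|\le\delta_M$. If $\nabla G_s(u)\ne0$, then $\tilde u=S_s^Mu$ lies in the support of $\chi$. Applying \eqref{stable} between the times $-s$ and $0$ gives $\|DS_s^M(u)\|\le M^{1/8}$. With $B_s=\{S_s^Mu_M\notin\Sigma\}$, it follows that
\begin{equation}\label{gradG}
|\nabla G_s|\le M^{3/8}\ \text{ outside }B_s,\qquad|\nabla G_s|\le M^3\ \text{ everywhere}.
\end{equation}
In particular, $F'$ satisfies the required bounds. By invariance and \eqref{transfer}, $\mu(B_s)\le CM^{-12}$.

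The function $G_s(u)$ is smooth in $(s,u)$, is supported in a fixed ball of $E_M$, and satisfies $\partial_sG_s=\cL_MG_s$. By \eqref{liouville} and the weak continuity of $g$,
\begin{equation}\label{duality}
\int G_0\,g_{t+\delta}\,d\mu-\int G_\delta\,g_t\,d\mu=\int_0^\delta\!\int\big((\cL-\cL_M)G_{\delta-s}\big)\,g_{t+s}\,d\mu\,ds.
\end{equation}

Now $(\cL-\cL_M)G_s$ is the derivative of $G_s$ in the direction $-iP_M(\cN-\cN^M)$. It therefore has the form
$$
\la\psi_1,\cN-\cN^M\ra+\overline{\la\psi_2,\cN-\cN^M\ra},
$$
where $\psi_1,\psi_2\in E_M$ depend only on $u_M$, and $\|\psi_i\|_2\le|\nabla G_s|$. By \eqref{remainder} and \eqref{transfer}, such a scalar product has $L^4(\mu)$ norm at most $M^{-3/4}\sup\|\psi_i\|_2$ for large $M$. We apply this separately to $\mathbf 1_{B_s^c}\psi_i$ and $\mathbf 1_{B_s}\psi_i$, which again depend only on $u_M$. With \eqref{gradG} and H\"older's inequality, we get
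$$
\|(\cL-\cL_M)G_s\|_{L^2(\mu)}\le2M^{-3/4}\big(M^{3/8}+M^3\mu(B_s)^{1/4}\big)\le CM^{-3/8}.
$$
Finally, $\|F-G_0\|_{L^2(\mu)}\le\mu(B_0)^{1/2}\le CM^{-6}$. Together with \eqref{duality}, these bounds give
$$
\Big|\int Fg_{t+\delta}\,d\mu-\int F'g_t\,d\mu\Big|\le CM^{-3/8}\sup_s\|g_s\|_{L^2(\mu)}.
$$
For large $M$, this proves Lemma \ref{lem-main}, and hence Theorem \ref{thm-unique}. \qed

\begin{thebibliography}{99}

\bibitem{AF} L. Ambrosio, A. Figalli, {\em On flows associated to Sobolev vector fields in Wiener spaces: an approach \`a la DiPerna--Lions}, J. Funct. Anal. 256 (2009).

\bibitem{AFS} Z. Ammari, S. Farhat, V. Sohinger, {\em Almost sure existence of global solutions for general initial value problems}, Adv. Math. 453 (2024).

\bibitem{ALR} Z. Ammari, Q. Liard, C. Rouffort, {\em On well-posedness for general hierarchy equations of Gross--Pitaevskii and Hartree type}, Arch. Ration. Mech. Anal. 238 (2020).

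\bibitem{Bog} V. I. Bogachev, {\em Gaussian Measures}, Amer. Math. Soc., 1998.

\bibitem{B} J. Bourgain, {\em Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem{BB} J. Bourgain, A. Bulut, {\em Almost sure global well posedness for the radial nonlinear Schr\"odinger equation on the unit ball I: the 2D case}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014).

\bibitem{BCST1} N. Burq, N. Camps, C. Sun, N. Tzvetkov, {\em The second Picard iteration of NLS on the 2d sphere does not regularize Gaussian random initial data}, preprint (2024).

\bibitem{BCST2} N. Burq, N. Camps, C. Sun, N. Tzvetkov, {\em Probabilistic well-posedness for the nonlinear Schr\"odinger equation on the 2d sphere I: positive regularities}, preprint (2024).

\bibitem{BGT1} N. Burq, P. G\'erard, N. Tzvetkov, {\em Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).

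\bibitem{BGT2} N. Burq, P. G\'erard, N. Tzvetkov, {\em Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. 138 (2007).

\bibitem{BTT} N. Burq, L. Thomann, N. Tzvetkov, {\em Remarks on the Gibbs measures for nonlinear dispersive equations}, Ann. Fac. Sci. Toulouse Math. 27 (2018).

\bibitem{CHPS} T. Chen, C. Hainzl, N. Pavlovi\'c, R. Seiringer, {\em Unconditional uniqueness for the cubic Gross--Pitaevskii hierarchy via quantum de Finetti}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{CH} X. Chen, J. Holmer, {\em The unconditional uniqueness for the energy-critical nonlinear Schr\"odinger equation on $\mathbb T^4$}, arXiv:2006.05915.

\bibitem{CHS} X. Chen, J. Holmer, S. Shen, {\em Uniqueness of global weak solutions for the defocusing energy-critical NLS}, arXiv:2611.14175.

\bibitem{Cr} A. B. Cruzeiro, {\em \'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires}, J. Funct. Anal. 54 (1983).

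\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, {\em Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two}, Ann. of Math. 200 (2024).

\bibitem{ESY} L. Erd\H os, B. Schlein, H.-T. Yau, {\em Derivation of the cubic non-linear Schr\"odinger equation from quantum dynamics of many-body systems}, Invent. Math. 167 (2007).

\bibitem{FOSW} C. Fan, Y. Ou, G. Staffilani, H. Wang, {\em 2D-defocusing nonlinear Schr\"odinger equation with random data on irrational tori}, Stoch. Partial Differ. Equ. Anal. Comput. 9 (2021).

\bibitem{FKSS1} J. Fr\"ohlich, A. Knowles, B. Schlein, V. Sohinger, {\em A microscopic derivation of time-dependent correlation functions of the 1D cubic nonlinear Schr\"odinger equation}, Adv. Math. 353 (2019).

\bibitem{FKSS2} J. Fr\"ohlich, A. Knowles, B. Schlein, V. Sohinger, {\em The mean-field limit of quantum Bose gases at positive temperature}, J. Amer. Math. Soc. 35 (2022).

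\bibitem{FKSS3} J. Fr\"ohlich, A. Knowles, B. Schlein, V. Sohinger, {\em The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas}, J. Eur. Math. Soc. 27 (2025); arXiv:2201.07632.

\bibitem{Ha} Z. Hani, {\em A bilinear oscillatory integral estimate and bilinear refinements to Strichartz estimates on closed manifolds}, Anal. PDE 5 (2012).

\bibitem{KM} S. Klainerman, M. Machedon, {\em On the uniqueness of solutions to the Gross--Pitaevskii hierarchy}, Comm. Math. Phys. 279 (2008).

\bibitem{LNR} M. Lewin, P. T. Nam, N. Rougerie, {\em Classical field theory limit of many-body quantum Gibbs states in 2D and 3D}, Invent. Math. 224 (2021).

\bibitem{LT} E. H. Lieb, W. Thirring, {\em Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, in Studies in Mathematical Physics, Princeton Univ. Press, 1976.

\bibitem{LPP} F. Lust-Piquard, G. Pisier, {\em Non commutative Khintchine and Paley inequalities}, Ark. Mat. 29 (1991).

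\bibitem{OT} T. Oh, L. Thomann, {\em A pedestrian approach to the invariant Gibbs measures for the 2-d defocusing nonlinear Schr\"odinger equations}, Stoch. Partial Differ. Equ. Anal. Comput. 6 (2018).

\bibitem{RS} A. Rout, V. Sohinger, {\em A microscopic derivation of Gibbs measures for the 1D focusing cubic nonlinear Schr\"odinger equation}, Comm. Partial Differential Equations 48 (2023).

\bibitem{So} C. D. Sogge, {\em Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016).

\bibitem{Ta} M. Tacy, {\em Semiclassical $L^p$ estimates of quasimodes on submanifolds}, Comm. Partial Differential Equations 35 (2010).

\bibitem{Tr} J. A. Tropp, {\em Second-order matrix concentration inequalities}, Appl. Comput. Harmon. Anal. 44 (2018).

\bibitem{Y} V. I. Yudovich, {\em Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid}, Math. Res. Lett. 2 (1995).

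\end{thebibliography}

\end{document}
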